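\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\antist}{ast}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\f}{f}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}

\title{A proof of the Dey--Pach conjecture on strongly crossing simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Dey and Pach conjectured that $n$ points in general position in $\R^d$ span at most $O(n^d)$ simplices of dimension $d$ such that no $r$ vertex-disjoint ones share an interior point. We prove this for all $d$ and $r$, with the optimal, linear, dependence on $r$.

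More precisely, we show that if a simplicial complex satisfies $\f_d>(d+1)^2(r-1)\f_{d-1}$, then every continuous map from it to $\R^d$ sends points of $r$ pairwise disjoint $d$-faces to one point. The proof uses a stress on the complex. It follows that the second selection lemma in $\R^d$ holds with exponent $d+1$, up to a logarithmic factor, and that $n$ points in $\R^d$ have $O(n^{d-1/d}(\log n)^{1-1/d})$ halving hyperplanes. These improve the previous bounds for $d\geq 3$ and for $d\geq 4$, respectively.
\end{abstract}

\section{Introduction and results}\label{sec:Introduction}
Let $P$ be a set of $n$ points in $\R^d$ in \emph{general position}, i.e.\ no $d+1$ of them lie on a hyperplane. Several $d$-simplices with vertices in $P$ are said to \emph{strongly cross} if their vertex sets are pairwise disjoint and their interiors have a point in common. For $r\geq 2$, let $\ex_d(n,r)$ be the largest size, over all such $P$, of a family of $d$-simplices with vertices in $P$ in which no $r$ members strongly cross. Motivated by the $k$-set problem, Dey and Pach \cite{DeyPach} proposed the following; see also \cite{Suk}.

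\begin{conjecture}\label{conj:DP}\cite{DeyPach}
For fixed $d$ and $r$, $\ex_d(n,r)=\Theta(n^d)$.
\end{conjecture}

They proved the case $r=2$, and Suk \cite{Suk} proved the case $d=2$, $r=3$. For general $d$ and $r$, the colored Tverberg theorem of \v{Z}ivaljevi\'c and Vre\'cica \cite{ZV}, together with Erd\H{o}s' theorem on complete partite hypergraphs \cite{Erdos}, leads to a bound $O(n^{d+1-c})$ for a small $c=c(d,r)>0$. The lower bound in the conjecture is easy. Here and below $\f_i(K)$ is the number of $i$-dimensional faces of a simplicial complex $K$, and $\|K\|$ is its geometric realization.

\begin{example}\label{ex:lower}
Fix $r-1$ out of $n$ vertices, and let $K$ be generated by the $(d+1)$-sets that contain exactly one of the fixed vertices. Then $K$ has no $r$ pairwise disjoint $d$-faces. It has $(r-1)\binom{n-r+1}{d}$ faces of dimension $d$, and $\f_d(K)/\f_{d-1}(K)\to r-1$ as $n\to\infty$.
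\end{example}

Our main result says that this ratio is extremal up to a factor depending only on $d$, even for continuous maps.

\begin{theorem}\label{thm:Main}
Let $d\geq 1$ and $r\geq 2$, and let $K$ be a finite simplicial complex with
$$\f_d(K)>(d+1)^2(r-1)\,\f_{d-1}(K).$$
Then for every continuous map $\varphi:\|K\|\to\R^d$ there are $r$ pairwise disjoint $d$-faces of $K$ whose images have a point in common.
\end{theorem}

No assumption such as being a prime power is made on $r$. After a perturbation argument, which passes from closed simplices to their interiors, Conjecture \ref{conj:DP} follows:

\begin{corollary}\label{cor:DP}
For all $d\geq 1$, $r\geq 2$ and $n\geq d+r$,
$$(r-1)\binom{n-r+1}{d}\leq \ex_d(n,r)\leq (d+2)^4(r-1)\binom{n}{d}.$$
\end{corollary}

The linear dependence on $r$ matters for the next two consequences. The \emph{second selection lemma} of B\'ar\'any, F\"uredi and Lov\'asz \cite{BFL} and of Alon, B\'ar\'any, F\"uredi and Kleitman \cite{ABFK} asserts that among any $\varepsilon\binom{n}{d+1}$ simplices spanned by $n$ points in $\R^d$, some $\Omega(\varepsilon^{s}n^{d+1})$ have a common point, where $s$ depends only on $d$. The exponent obtained from \cite{ABFK,ZV} is $s=(4d+1)^{d+1}$. Rubin \cite{Rubin} lowered it to any $s>(d^4+d)(d+1)$, which is the best bound known to us for $d\geq 3$. In the plane one can take $s=3$ up to logarithmic factors \cite{ACEGSW,NivaschSharir}. We obtain the exponent $d+1$ in every dimension. Logarithms are natural throughout.

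\begin{corollary}\label{cor:selection}
For every $d\geq 1$ there is $c_d>0$ with the following property. Let $P$ be a set of $n\geq d+1$ points in $\R^d$, and let $E$ be a family of $\varepsilon\binom{n}{d+1}>0$ subsets of $P$ of size $d+1$. Then some point of $\R^d$ lies in the convex hulls of at least
$$c_d\,\frac{\varepsilon^{d+1}n^{d+1}}{\log^d(2/\varepsilon)}$$
members of $E$.
\end{corollary}

A \emph{$j$-facet} of a set $P\subset\R^d$ in general position is a simplex spanned by $d$ points of $P$ whose affine hull has exactly $j$ points of $P$ strictly on one of its sides. For $j=(n-d)/2$ these affine hulls are the \emph{halving hyperplanes} of $P$.

\begin{corollary}\label{cor:halving}
Fix $d\geq 2$. For every $j$, a set of $n$ points in general position in $\R^d$ has
$$O\big(n^{d-1/d}(\log n)^{1-1/d}\big)$$
$j$-facets, where the implied constant depends only on $d$.
\end{corollary}

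The best earlier bounds known to us are Sharir's $O(n^{4-1/18})$ for $d=4$ \cite{Sharir}, and Rubin's $O(n^{d-1/s})$, for any $s>d(d-1)^4+d(d-1)$, for $d\geq 5$ \cite{Rubin}. Corollary \ref{cor:halving} improves both. For $d=2$ and $d=3$ the bounds of Dey \cite{Dey} and of Sharir, Smorodinsky and Tardos \cite{SST} remain better.

The proof of Theorem \ref{thm:Main} has some resemblance to the work of Nevo and Novinsky \cite{NN} on polytopes with $g_2=1$. Following Kalai \cite{Kalai}, they turn a count of faces into a stress. They then determine which vertices participate in it by examining antistars, and conclude with a homological obstruction. We work with the higher-dimensional stresses of balanced complexes studied by Kalai, Nevo and Novik \cite{KNN}. The new step, Proposition \ref{prop:carrier}, is that a single stress supplies compatible fillings of cycles in the antistars of all small sets of vertices. The obstruction is the Hopf trace formula. The idea of filling cell by cell over a fine triangulation of the target comes from Gromov's proof of his overlap theorem \cite{Gromov}; compare also Karasev \cite{Karasev}. For $d=1$ the fillings play the role of the havens of Seymour and Thomas \cite{SeymourThomas}.

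Section \ref{sec:Background} recalls the facts we need from topology and convexity, and establishes the results on stresses. In Section \ref{sec:Proofs} we prove Theorem \ref{thm:Main}, derive the three corollaries, and state some open problems.

\section{Background}\label{sec:Background}
\paragraph{Complexes and convexity.}
Our references are \cite{Munkres} for simplicial homology and \cite{Matousek} for convexity. All complexes are finite, and chains have real coefficients. For a set $A$ of vertices of $K$, the \emph{antistar} of $A$ is the subcomplex
$$\antist(A)=\antist(A,K)=\{F\in K:\ F\cap A=\emptyset\}.$$
We write $C(K)$ for the simplicial chain complex of $K$, and $\tilde C(K)$ for the augmented one, in which the empty face spans $\tilde C_{-1}(K)=\R$. A chain map is \emph{augmentation preserving} if it sends each vertex to a $0$-chain whose coefficients add up to $1$.

\begin{lemma}\label{lem:Hopf}(Hopf trace formula, \cite[\S 22]{Munkres})
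Let $T$ be a contractible simplicial complex and let $\phi:C(T)\to C(T)$ be an augmentation preserving chain map. Then the alternating sum of the traces of $\phi$ on the chain groups is $1$. In particular, some nonempty face $\beta$ of $T$ has a nonzero coefficient in $\phi(\beta)$.
\end{lemma}

We also use the simplicial approximation theorem \cite[\S 16]{Munkres}: for a continuous map $\varphi:\|K\|\to\|T\|$ there are a subdivision $K'$ of $K$ and a simplicial map $g:K'\to T$ such that, for every point $x$, the points $g(x)$ and $\varphi(x)$ lie in a common simplex of $T$.

The following consequence of Helly's theorem is needed only for Corollary \ref{cor:selection}.

\begin{lemma}\label{lem:lex}(\cite[Lemma 8.1.2]{Matousek})
Let $r\geq d$ compact convex sets in $\R^d$ have a nonempty intersection. Then the lexicographically smallest point of this intersection is also the lexicographically smallest point of the intersection of some $d$ of the sets.
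\end{lemma}

\paragraph{Stresses.}
Let $K$ be a \emph{balanced} complex: its vertex set is partitioned into color classes $V_0,\dots,V_d$, and each face has at most one vertex in each class. Fix distinct real numbers $t_v$, one for each vertex $v$, and an integer $m\geq 1$. A \emph{stress of order $m$} on $K$ is a real function $\omega$ on the $d$-faces of $K$ such that
\begin{equation}\label{eq:stress}
\sum_{v\notin G:\ G\cup\{v\}\in K}\omega(G\cup\{v\})\,t_v^{\,j}=0
\end{equation}
for every $(d-1)$-face $G$ and every $0\leq j<m$. These are equilibrium conditions of the kind considered in \cite{KNN}, with each color class placed on the moment curve in $\R^m$. There are $\f_d(K)$ unknowns and $m\f_{d-1}(K)$ equations, so:

\begin{lemma}\label{lem:count}
If $K$ is balanced and $\f_d(K)>m\f_{d-1}(K)$, then $K$ has a nonzero stress of order $m$.
\end{lemma}

A face \emph{participates} in $\omega$ if it is contained in a $d$-face on which $\omega$ is nonzero. The participating faces form a subcomplex, on which $\omega$ is again a stress. Call a set $A$ of vertices \emph{small} if $|A\cap V_i|\leq m$ for every $i$.

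\begin{lemma}\label{lem:participate}
Let $\omega$ be a stress of order $m$ and let $A$ be small. Every participating face that is disjoint from $A$ is contained in a participating $d$-face that is disjoint from $A$.
\end{lemma}
\begin{proof}
Let $F$ be such a face. Among the participating $d$-faces containing $F$, choose $H$ with $|H\cap A|$ minimal. Suppose that $v\in H\cap A$, say $v\in V_i$, and put $G=H\setminus\{v\}$. Any $m$ or fewer of the vectors $(1,t_u,\dots,t_u^{m-1})$ are linearly independent. Hence, by \eqref{eq:stress}, there are at least $m+1$ vertices $u\in V_i$ with $\omega(G\cup\{u\})\neq 0$. One of them is not in $A$. For this $u$ the face $G\cup\{u\}$ contains $F$, which contradicts the choice of $H$.
\end{proof}

The antistar of a small set may have homology in every dimension, so the acyclic carrier theorem does not apply to it. A stress allows us to use acyclic carriers in an auxiliary chain complex instead.

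\begin{proposition}\label{prop:carrier}
Let $K$ be a balanced complex with a nonzero stress $\omega$ of order $m$, and let $T$ be a simplicial complex of dimension at most $d$. Suppose that a small set $A_\beta$ of vertices of $K$ is given for each nonempty face $\beta\in T$, and that
$$\emptyset\neq\beta'\subseteq\beta\quad\Longrightarrow\quad A_{\beta'}\supseteq A_\beta .$$
Then there is an augmentation preserving chain map $\gamma:C(T)\to C(K)$ such that $\gamma(\beta)$ is supported on $\antist(A_\beta)$ for every $\beta$.
\end{proposition}
\begin{proof}
Let $(e_v)_{v\in V_i}$ be the standard basis of $\R^{V_i}$. Let $W_i\subseteq\R^{V_i}$ be spanned by the vectors $\sum_{v\in V_i}t_v^{\,j}e_v$ for $0\leq j<m$, and put $Q_i=\R^{V_i}/W_i$. We regard $\omega$ as a multilinear form on $\R^{V_0}\times\dots\times\R^{V_d}$, by setting $\omega(e_{v_0},\dots,e_{v_d})=\omega(\{v_0,\dots,v_d\})$ if this set is a face of $K$, and $0$ otherwise. By \eqref{eq:stress}, this form vanishes whenever its $i$-th argument lies in $W_i$. So its $i$-th argument may be taken either in $\R^{V_i}$ or in $Q_i$.

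\emph{Step 1: the auxiliary complexes.}
For a small set $A$, let $D^{(i)}(A)$ be the two-term chain complex
$$\R^{V_i\setminus A}\longrightarrow Q_i$$
in degrees $1$ and $0$, whose differential is the restriction of the quotient map. This differential is onto. Indeed, as $|A\cap V_i|\leq m$, any $x\in\R^{V_i}$ agrees on $A\cap V_i$ with some $w\in W_i$, by polynomial interpolation; then $x-w\in\R^{V_i\setminus A}$. Put
$$D(A)=D^{(0)}(A)\otimes\dots\otimes D^{(d)}(A).$$
Each factor has homology only in degree $1$. By the K\"unneth formula,
\begin{equation}\label{eq:acyclic}
H_k(D(A))=0\qquad\text{for }0\leq k\leq d.
\end{equation}
If $A'\supseteq A$ then $D(A')$ is a subcomplex of $D(A)$. All of these are subcomplexes of $D=D(\emptyset)$, and they have the same part $D_0=Q_0\otimes\dots\otimes Q_d$ in degree $0$.

\emph{Step 2: a chain map from $D$ to $K$.}
The space $D_k$ is spanned by the tensors $x_0\otimes\dots\otimes x_d$ in which $x_i=e_{v_i}\in\R^{V_i}$ for $k$ indices $i_1<\dots<i_k$, and $x_i\in Q_i$ for the other indices. Define $\psi:D_k\to\tilde C_{k-1}(K)$ by
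$$\psi(x_0\otimes\dots\otimes x_d)=\omega(x_0,\dots,x_d)\,[v_{i_1},\dots,v_{i_k}].$$
This makes sense, since the scalar is zero unless $\{v_{i_1},\dots,v_{i_k}\}\in K$. The differential of such a tensor is a sum of $k$ terms. The $l$-th term has sign $(-1)^{l-1}$ and is obtained by replacing $e_{v_{i_l}}$ with its class in $Q_{i_l}$. The replacement does not change the scalar $\omega(x_0,\dots,x_d)$, and it deletes $v_{i_l}$ from the simplex. Thus $\psi$ commutes with the differentials. By construction,
$$\psi(D(A))\subseteq\tilde C(\antist(A)).$$
Since $\omega\neq 0$, there is $\xi\in D_0$ with $\psi(\xi)=1\in\tilde C_{-1}(K)$.

\emph{Step 3: a chain map from $T$ to $D$.}
Orient the faces of $T$. We define $\kappa:\tilde C_{k-1}(T)\to D_k$ by induction on $k$, so that $\kappa$ commutes with the differentials and $\kappa(\beta)\in D(A_\beta)$ for every nonempty $\beta$. Put $\kappa(\emptyset)=\xi$. Let $\beta$ have $k$ vertices, $1\leq k\leq d+1$. Then $\kappa(\partial\beta)$ is a cycle of degree $k-1\leq d$. It lies in $D(A_\beta)$: for $k=1$ it is $\xi$, and for $k>1$ we have $D(A_{\beta'})\subseteq D(A_\beta)$ for each facet $\beta'$ of $\beta$. By \eqref{eq:acyclic} it is the boundary of an element of $D(A_\beta)$, which we take as $\kappa(\beta)$.

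The composition $\psi\kappa:\tilde C(T)\to\tilde C(K)$ is a chain map and is the identity in degree $-1$. Its restriction to nonnegative degrees is the required map $\gamma$.
\end{proof}

\section{Proof of Theorem \ref{thm:Main} and its corollaries}\label{sec:Proofs}
We first treat balanced complexes.

\begin{proposition}\label{prop:balanced}
Let $K$ be a balanced complex with color classes $V_0,\dots,V_d$ which has a nonzero stress of order $m=(d+1)(r-1)$. Then for every continuous $\varphi:\|K\|\to\R^d$ there are $r$ pairwise disjoint $d$-faces of $K$ whose images have a point in common.
\end{proposition}
\begin{proof}
Passing to a subcomplex, we may assume that every face of $K$ participates in the stress. Suppose that the assertion fails for $\varphi$.

For $y\in\R^d$, choose a maximal family of pairwise disjoint $d$-faces whose images contain $y$, and let $B_y$ be the union of this possibly empty family. Then $B_y$ has at most $r-1$ vertices of each color. We claim that
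\begin{equation}\label{eq:miss}
y\notin\varphi(\|\antist(B_y)\|).
\end{equation}
Otherwise $y$ lies in the image of a face that is disjoint from $B_y$. By Lemma \ref{lem:participate} it then lies in the image of a $d$-face that is disjoint from $B_y$, contrary to maximality.

Let $S\subset\R^d$ be a $d$-simplex containing $\varphi(\|K\|)$. By \eqref{eq:miss} and compactness, there is $\delta>0$ such that for every $a\in S$ we can choose $y(a)\in S$ with
\begin{equation}\label{eq:far}
|a-\varphi(x)|>2\delta\qquad\text{for all }x\in\|\antist(B_{y(a)})\|.
\end{equation}
Let $T_0$ be a triangulation of $S$ whose simplices have diameter less than $\delta$, and let $T$ be its barycentric subdivision. A nonempty face $\beta$ of $T$ is a chain $\tau_0\subset\dots\subset\tau_k$ of nonempty faces of $T_0$. Put
$$A_\beta=\bigcup_{a\text{ a vertex of }\tau_0}B_{y(a)}.$$
This set has at most $(d+1)(r-1)=m$ vertices of each color, so it is small. The least element of a subchain of $\beta$ contains $\tau_0$, so $A_{\beta'}\supseteq A_\beta$ for $\emptyset\neq\beta'\subseteq\beta$. Let $\gamma:C(T)\to C(K)$ be the chain map given by Proposition \ref{prop:carrier}.

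Let $g:K'\to T$ be a simplicial approximation of $\varphi$, so that $|g(x)-\varphi(x)|<\delta$ for all $x$. Let $\mathrm{sd}:C(K)\to C(K')$ be the subdivision chain map. Then
$$\phi=g_\#\circ\mathrm{sd}\circ\gamma:\ C(T)\to C(T)$$
is augmentation preserving, and $\phi(\beta)$ is supported on $g(\|\antist(A_\beta)\|)$.

Fix $\beta=(\tau_0\subset\dots\subset\tau_k)$ and a vertex $a$ of $\tau_0$. The simplex $\beta$ lies in $\tau_k$, so each of its points is at distance less than $\delta$ from $a$. On the other hand $A_\beta\supseteq B_{y(a)}$, so by \eqref{eq:far} each point of $g(\|\antist(A_\beta)\|)$ is at distance more than $\delta$ from $a$. Hence the coefficient of $\beta$ in $\phi(\beta)$ is zero. This holds for every $\beta$, contradicting Lemma \ref{lem:Hopf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Color the vertices of $K$ independently and uniformly at random with the colors $0,\dots,d$. Let $L$ be the balanced subcomplex of the faces whose vertices receive distinct colors. A $d$-face belongs to $L$ with probability $p=(d+1)!/(d+1)^{d+1}$, and a $(d-1)$-face with probability $(d+1)p$. Put $m=(d+1)(r-1)$. The expectation of $\f_d(L)-m\f_{d-1}(L)$ is
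$$p\,\big(\f_d(K)-(d+1)^2(r-1)\f_{d-1}(K)\big)>0.$$
By Lemma \ref{lem:count}, for some coloring $L$ has a nonzero stress of order $m$. Apply Proposition \ref{prop:balanced} to the restriction of $\varphi$ to $\|L\|$.
\end{proof}

Theorem \ref{thm:Main} produces closed simplices with a common point. Even for $P$ in general position, many vertex-disjoint simplices may touch at a point without their interiors meeting. The next proposition removes such contacts.

\begin{proposition}\label{prop:perturb}
Let $P\subset\R^d$ be finite. Let $E$ be a nonempty family of affinely independent $(d+1)$-subsets of $P$, no $r$ of which span strongly crossing simplices. Then there is a map $\pi:P\to\R^d$ such that, whenever $F_1,\dots,F_N\in E$ are pairwise disjoint and the sets $\conv\pi(F_i)$ have a common point,
$$N\leq(d+2)(r-1)+(d+1)^2.$$
\end{proposition}
\begin{proof}
Choose a vector $u$ that is parallel to no facet of any of the simplices $\conv F$, $F\in E$. For $v\in F\in E$, let $\lambda_{F,v}$ be the barycentric coordinate of $v$ with respect to $F$, an affine function on $\R^d$. By the choice of $u$, there are a number $\mu_{F,v}\neq 0$ and an affine function $\ell_{F,v}$ with
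\begin{equation}\label{eq:bary}
\lambda_{F,v}(z-su)=\mu_{F,v}\,(\ell_{F,v}(z)-s)\qquad(z\in\R^d,\ s\in\R).
\end{equation}
Let $\mathcal L$ be the finite set of the functions $\ell_{F,v}$. Choose $C\geq 2$ such that $C^{-1}\leq|\mu_{F,v}|\leq C$ for all $F$ and $v$, and such that whenever a member of $\mathcal L$ is a linear combination of linearly independent members of $\mathcal L$, the absolute values of the coefficients add up to at most $C$. Put $M=2(d+1)C^2$. Choose numbers $\eta_v$, $v\in P$, with
$$0<\eta_v\leq\frac{1}{2(d+1)C},$$
such that for any two different points of $P$ the larger of their two numbers exceeds $M^2$ times the smaller. Define $\pi(v)=v+\eta_vu$.

Fix $z\in\R^d$. We first show that there are positive numbers $a_1,\dots,a_k$, with $k\leq d+1$, such that every nonzero value $|\ell(z)|$, $\ell\in\mathcal L$, lies in
$$U=\bigcup_{i=1}^k[a_i,Ca_i].$$
List $\mathcal L$ in nondecreasing order of $|\ell(z)|$, and mark each function that is not in the span of its predecessors. At most $d+1$ functions are marked. Given $\ell$, let $b$ be the last marked function that does not come after $\ell$. Then $\ell$ is a combination of the marked functions up to $b$, so $|b(z)|\leq|\ell(z)|\leq C|b(z)|$. Thus the nonzero values $|b(z)|$ of the marked functions serve as the $a_i$.

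Now let $F\in E$ with $z\in\conv\pi(F)$, and write $z=\sum_{v\in F}\alpha_v\pi(v)$ as a convex combination. Put $s=\sum_{v\in F}\alpha_v\eta_v>0$. Then $z-su=\sum_{v\in F}\alpha_vv$, so $\alpha_v=\lambda_{F,v}(z-su)$.

Case 1: $s\notin U$. Let $I$ be the component of $(0,\infty)\setminus U$ that contains $s$. By \eqref{eq:bary}, none of the functions $s'\mapsto\lambda_{F,v}(z-s'u)$ vanishes on $I$. They are nonnegative at $s$, hence positive on $I$. So $z-s'u$ is an interior point of $\conv F$ for every $s'\in I$. Consequently at most $r-1$ pairwise disjoint sets $F$ lead to the same component $I$. There are at most $d+2$ components.

Case 2: $s\in[a_j,Ca_j]$ for some $j$. Choose $v\in F$ with $s/(d+1)\leq\alpha_v\eta_v\leq s$, and write $\ell=\ell_{F,v}$. By \eqref{eq:bary}, $|\ell(z)-s|=\alpha_v/|\mu_{F,v}|$, so
$$2s\leq\frac{s}{(d+1)C\eta_v}\leq|\ell(z)-s|\leq\frac{Cs}{\eta_v}.$$
It follows that
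$$\frac{s}{2(d+1)C\eta_v}\leq|\ell(z)|\leq\frac{2Cs}{\eta_v}.$$
In particular $\ell(z)\neq 0$, so $|\ell(z)|\in[a_i,Ca_i]$ for some $i$. Therefore
$$M^{-1}\,\frac{a_j}{a_i}\leq\eta_v\leq M\,\frac{a_j}{a_i}.$$
For each pair $(i,j)$ at most one $v\in P$ satisfies these inequalities. So every $F$ in this case meets a set of at most $(d+1)^2$ points that depends only on $z$.

Adding the bounds from the two cases completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DP}]
The lower bound is Example \ref{ex:lower}. For the upper bound, let $E$ be the family of vertex sets of the simplices, let $K$ be the abstract complex generated by $E$, and let $\pi$ be as in Proposition \ref{prop:perturb}. Extend $\pi$ affinely over each face of $K$. Theorem \ref{thm:Main}, with $r$ replaced by $(d+2)(r-1)+(d+1)^2+1$, gives
$$|E|\leq(d+1)^2\big((d+2)(r-1)+(d+1)^2\big)\binom nd\leq(d+2)^4(r-1)\binom nd.\qedhere$$
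\end{proof}

For the selection lemma we use random sampling in the manner of Clarkson and Shor \cite{ClarksonShor}, and apply Theorem \ref{thm:Main} with $r$ of order $\log(2/\varepsilon)$. In the next two proofs, $\lesssim$ and $\gtrsim$ hide positive factors that depend only on $d$.

\begin{proof}[Proof of Corollary \ref{cor:selection}]
Let $\Delta$ be the largest number of members of $E$ whose convex hulls have a common point. Put
$$k=\lceil\log(2/\varepsilon)\rceil,\qquad r=k+d,\qquad q=\frac{2(d+1)^2r\binom nd}{|E|}=\frac{2(d+1)^3r}{\varepsilon(n-d)}.$$
Then $q\lesssim k/(\varepsilon n)$ and $k\leq 3\log(2/\varepsilon)$. It suffices to prove that $\Delta\gtrsim(\varepsilon n)^{d+1}/k^d$.

Suppose first that $q>1$, so that $\varepsilon n\lesssim k$. Some point of $P$ belongs to at least $(d+1)|E|/n=\varepsilon\binom{n-1}{d}$ members of $E$. Hence $\Delta\gtrsim\varepsilon n\gtrsim(\varepsilon n)^{d+1}/k^d$.

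Now let $q\leq 1$. Call a set of $r$ members of $E$ \emph{bad} if they are pairwise disjoint and their convex hulls have a common point, and let $N$ be the number of bad sets. By Lemma \ref{lem:lex}, each bad set consists of $d$ members, which determine a point, and $k$ further members whose convex hulls contain that point. Thus
\begin{equation}\label{eq:upper}
N\leq|E|^d\binom{\Delta}{k}\leq|E|^d\Big(\frac{e\Delta}{k}\Big)^k.
\end{equation}

Form $P'\subseteq P$ by keeping each point independently with probability $q$. Let $E'$ consist of the members of $E$ that are contained in $P'$, and let $N'$ be the number of bad sets in $E'$. Deleting at most $N'$ members of $E'$ destroys all of these. Theorem \ref{thm:Main}, applied to the complex generated by the remaining members, gives
$$|E'|\leq(d+1)^2(r-1)\binom{|P'|}{d}+N'.$$
Put $X=q^{d+1}|E|$. A bad set has exactly $r(d+1)$ vertices, so taking expectations yields
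$$X\leq(d+1)^2(r-1)\,q^d\binom nd+q^{r(d+1)}N\leq\frac X2+q^{r(d+1)}N.$$
Together with \eqref{eq:upper}, this gives
$$\frac X2\leq X^d\Big(\frac{e\,q^{d+1}\Delta}{k}\Big)^k.$$
We have $X\lesssim k^{d+1}\varepsilon^{-d}$, and both $k$ and $1/\varepsilon$ are at most $e^k$. So $(2X^{d-1})^{1/k}\lesssim 1$, and therefore
$$\Delta\gtrsim\frac{k}{q^{d+1}}\gtrsim\frac{(\varepsilon n)^{d+1}}{k^d}.\qedhere$$
\end{proof}

The passage from a selection lemma to $j$-facets is due to B\'ar\'any, F\"uredi and Lov\'asz \cite{BFL}, and rests on a lemma of Lov\'asz; see \cite[Chapter 11]{Matousek}. We include the argument for completeness.

\begin{proof}[Proof of Corollary \ref{cor:halving}]
Choose the vertical direction generically, so that the vertical projection $\bar P\subset\R^{d-1}$ of $P$ consists of $n$ points in general position. By symmetry it suffices to count the $j$-facets with exactly $j$ points above their affine hulls. Let $E$ be the family of their projected vertex sets, and write $|E|=\varepsilon\binom nd$; we may assume $E\neq\emptyset$. We claim that every $y\in\R^{d-1}$ lies in $O(n^{d-1})$ of the simplices $\conv F$, $F\in E$.

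Let $G$ be a set of $d-1$ points of $P$, with projection $\bar G$. Rotate a hyperplane about the affine hull of $G$ through half a turn, starting and ending in the vertical position. The number of points above the hyperplane changes by one whenever it passes a point of $P\setminus G$. Whether the number rises or falls depends only on the side of the affine hull of $\bar G$ to which that point projects. The members of $E$ containing $\bar G$ correspond to the changes between $j$ and $j+1$, and among these, rises and falls alternate. So the numbers of such members on the two sides of $\bar G$ differ by at most one.

Now move a point along a generic line in $\R^{d-1}$, starting far away. It crosses each $\conv\bar G$ at most once, and each crossing changes the number of simplices containing the point by at most one. Hence a generic point lies in at most $\binom{n}{d-1}$ of the simplices. It follows that $y$ lies in the interiors of at most $\binom n{d-1}$ of them.

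If $y$ lies on the boundary of $\conv F$, let $H\subsetneq F$ be the face that contains $y$ in its relative interior, and pick $v\in H$. The flat spanned by $y$ and $H\setminus\{v\}$ is the affine hull of $H$. By general position it contains no point of $\bar P$ outside $H$. So $F$ is determined by the pair $(F\setminus\{v\},H\setminus\{v\})$, and there are at most $2^{d-1}\binom n{d-1}$ such $F$. This proves the claim.

Corollary \ref{cor:selection}, applied in $\R^{d-1}$, now gives
$$\frac{\varepsilon^dn^d}{\log^{d-1}(2/\varepsilon)}\lesssim n^{d-1}.$$
As $\varepsilon\geq n^{-d}$, we have $\log(2/\varepsilon)\lesssim\log n$. Thus $\varepsilon\lesssim n^{-1/d}(\log n)^{1-1/d}$, as required.
\end{proof}

\begin{remarks}
(1) A \emph{$k$-set} of $P$ is a subset of size $k$ cut off by a halfspace. By the standard reductions in \cite[Section 11.1]{Matousek}, the bound of Corollary \ref{cor:halving} also holds for the number of $k$-sets, for every $k$. We do not determine the true order of magnitude. For fixed $d$, the known lower bounds for halving hyperplanes are of the form $n^{d-1+o(1)}$.

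(2) For $r=2$ and piecewise linear maps, a linear bound on $\f_d/\f_{d-1}$ is known even when the target is $\R^{2d}$. This is the Gr\"unbaum--Kalai--Sarkaria inequality, proved by Adiprasito \cite{Adiprasito}, also by means of stresses. Our argument handles every $r$, but it is limited to targets of dimension $d$, because \eqref{eq:acyclic} stops at degree $d$.
\end{remarks}

By Example \ref{ex:lower}, the factor $(d+1)^2$ in Theorem \ref{thm:Main} cannot be replaced by a number smaller than $1$.

\begin{problem}
What is the smallest factor for which Theorem \ref{thm:Main} holds?
\end{problem}

In the proof of Corollary \ref{cor:selection}, convexity enters only through Lemma \ref{lem:lex}, and the logarithm pays for the factor $|E|^d$ in \eqref{eq:upper}.

\begin{problem}
Does Corollary \ref{cor:selection} hold without the logarithmic factor? Does it hold for arbitrary continuous maps of the complex generated by $E$?
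\end{problem}

\end{document}
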